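# The critical dimension for wavefronts of branching Brownian motion in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider branching Brownian motion in $\mathbb R^d$ among weak mild Poissonian obstacles, together with the associated random KPP equation. We prove that the maximal displacement in a given direction is tight around a deterministic function of time *if and only if* $d\ge4$. For $d\le3$ its fluctuations diverge, however weak the obstacles are, and in the plane they are at least of order $t^{1/5}$. For $d\ge4$ the centered displacement converges in law, and the solution of the KPP equation converges to a *random travelling wave*. The marginal case $d=3$ is settled by cutting the medium along a hyperplane and rotating one half of it.

*MSC:* 60J80; 60K37; 35K57

*Keywords:* Poissonian obstacles; Branching Brownian motion; Random KPP equation; Travelling waves; Rough fronts

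# 1. Introduction

## 1.1. Model

Let $\omega$ be a Poisson point process on $\mathbb R^d$ with intensity $\nu>0$ and law $\mathbf P$. Fix $a>0$ and $0<\beta_1<\beta_2$, and put
$$K:=\bigcup_{x\in\omega}\overline B(x,a),\qquad \beta:=\beta_11_K+\beta_21_{K^c}.$$
Given $\omega$, let $Z$ be the dyadic branching Brownian motion (BBM) with branching rate $\beta$, started from one particle at the origin. This is Engländer's *BBM with mild obstacles* [12]. Its quenched law is $P^\omega$, and its annealed law is $\mathsf P:=\mathbf P\otimes P^\omega$.

Write $x=(x_1,x^\perp)$, and let $\omega^x$ be the environment seen from $x$. We study
$$M_t:=\max\{x_1:x\in\operatorname{supp}Z_t\}.$$
By McKean's representation, $u(t,x):=P^{\omega^x}(M_t\ge-x_1)$ is the mild solution of the *random KPP equation*
$$\partial_tu=\tfrac12\Delta u+\beta u(1-u)\tag{1}$$
with initial condition $1_{\{x_1\ge0\}}$. We abbreviate
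$$h:=\beta_2-\beta_1,\quad v_0:=\sqrt{2\beta_2},\quad\lambda:=\nu|B(0,a)|,\quad p:=e^{-\lambda},\quad\bar\beta:=\mathbf E\beta(0)=\beta_1+ph .$$
A statement holds *for weak obstacles* if it holds for all $h\in(0,h_0)$, where $h_0=h_0(d,\nu,a,\beta_2)>0$.

## 1.2. Motivation

(1) *Wavefronts in a random medium.* Engländer [12] proved a law of large numbers for the mass of $Z$, later made almost sure by Öz [20], and an upper bound on its spread. He singled out the description of wavefronts for $d>1$ as an open problem. The linear term is understood in many related models [8, 14, 18], but it does not tell us whether a wave forms.

(2) *Beyond the linear term.* Without obstacles, $M_t-v_0t+\frac3{2v_0}\log t$ converges in law and $u$ converges to a travelling wave [3, 17]. The logarithmic correction persists in periodic media [15, 21]. In one-dimensional random media, under a condition on the speed, the front has Gaussian fluctuations of order $\sqrt t$ [5, 11], although the maximum is tight around its quenched median [4, 6]. These results rely on the geometry of the line. We know of no published result that decides whether the front in a random medium of dimension $d\ge2$ has bounded fluctuations.

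(3) *Polymers and first passage percolation.* For one random walk crossing a weak random potential, the quenched and annealed Lyapunov exponents agree when $d\ge4$ [13, 16, 25] and differ when $d=2,3$ [26]. A difference of exponents does not by itself give unbounded fluctuations. The classical lower bounds on fluctuations [19, 23, 24] give divergence in the plane, and $d=3$ is exactly where they degenerate.

## 1.3. Outline

Section 2 introduces two speeds. Section 3 states the results and Section 4 lists open problems. Section 5 contains preparations and proves the claims of Section 2. Theorems 1 and 2 are proved in Sections 6 and 7, which are independent of each other.

# 2. Some preliminary claims

The first claim is of a familiar kind; compare [8] and [22, Chapter 5]. Let $T_s(x,y)$ be the kernel of the semigroup generated by $\frac12\Delta+\beta$.

**Claim 1 (Quenched speed).** *There is a deterministic, radial, convex function $I$ with*
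$$\tfrac12|w|^2-\beta_2\le I(w)\le\tfrac12|w|^2-\bar\beta$$
*such that, for all $C,\varepsilon>0$,*
$$\sup_{|x|,|y|\le Ct,\ \varepsilon t\le s\le t}\Big|\log T_s(x,y)+sI\Big(\frac{y-x}s\Big)\Big|=o(t)\quad\text{in }\mathbf P\text{-probability}.\tag{2}$$
*Moreover $M_t/t\to v_*$ in $\mathsf P$-probability, where $v_*$ is the radius of the sphere $\{I=0\}$.*

Let $W$ be Brownian motion with law $\mathbb P$, and let $H_L$ be the time at which its first coordinate first reaches $L$. For $g>\beta_2$ put
$$\alpha(g):=-\lim_{L\to\infty}\frac1L\log\mathbf E\,\mathbb E\exp\int_0^{H_L}(\beta(W_s)-g)\,ds .$$

**Claim 2 (Annealed speed).** *For weak obstacles, $g/\alpha(g)$ has a unique minimizer $\gamma>\beta_2$. With $\mu:=\alpha(\gamma)$, the speed $v:=\gamma/\mu$ is strictly smaller than $v_0$.*

# 3. Results

## 3.1. Rough fronts in low dimensions

**Theorem 1.** *Let $d\le3$. For weak obstacles there are $\kappa>0$ and $\sigma(t)\to\infty$ such that, for all large $t$,*
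$$\inf_{m\in\mathbb R}\mathsf P\big(|M_t-m|>\sigma(t)\big)\ge\kappa .$$
*One can take $\sigma(t)=ct^{1/2}$ if $d=1$ and $\sigma(t)=ct^{1/5}$ if $d=2$, with $c>0$.*

In particular, the annealed variance of $M_t$ tends to infinity. The width of the averaged profile $\mathbf Eu(t,\cdot)$ also diverges.

## 3.2. Travelling waves in high dimensions

**Theorem 2.** *Let $d\ge4$ and $m(t):=vt-\frac3{2\mu}\log t$. For weak obstacles there is a random variable $D$, with $0<D<\infty$ $\mathsf P$-a.s., such that for every $\xi\in\mathbb R$,*
$$P^\omega\big(M_t\le m(t)+\xi\big)\to E^\omega\exp(-De^{-\mu\xi})\quad\text{in }\mathbf P\text{-probability}.\tag{3}$$
*Put $U(\xi,\omega):=1-E^\omega\exp(-De^{\mu\xi})$, which increases from $0$ to $1$ in $\xi$. The field $U(x_1+vt,\omega^x)$ has a version that solves (1) on $\mathbb R\times\mathbb R^d$, and*
$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R^d}\mathbf E\big|u(t,x)-U(x_1+m(t),\omega^x)\big|=0.\tag{4}$$

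**Corollary (Critical dimension).** *For weak obstacles, $M_t$ is tight under $\mathsf P$ after some deterministic centering if and only if $d\ge4$.*

**Remark (Sources of the methods).** The proof of Theorem 1 follows the plan of [19, 23, 24]. Small fluctuations confine the optimal paths to a narrow region, where the medium can be perturbed at little cost. The perturbation is a coupling in the spirit of [7]. For $d=3$ the confinement must be sharp on many scales. Exact shear invariance is used for such a purpose in [9], but our model has none. Lemma 5 is our substitute, and it is the main new step.

For Theorem 2, the renewal structure is a continuous version of the one in [13, 16, 25], and the treatment of the barriers follows Aïdékon [1]. What has to be added is control of the interaction of two lineages through the medium when both obey barriers. This is Lemma 7.

# 4. Further problems

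## 4.1. Strong obstacles

Both theorems are proved only for weak obstacles. We expect Theorem 1 to hold for every $h$. For $d\ge4$, is there a transition to a rough front as the obstacles become stronger?

## 4.2. Rates

Our proof gives no rate for $\sigma(t)$ when $d=3$. For $d=2$, KPZ scaling predicts $t^{1/3}$. We also do not know whether (3) holds for almost every $\omega$.

# 5. Preparations

By Brownian scaling we assume $a\le1/2$. We also take $h_0\le\beta_2/2$.

## 5.1. Marks

Start with a free BBM of rate $\beta_2$, independent of $\omega$. At each branching, with probability $h/\beta_2$, flag one of the two offspring. The *marks* of a lineage are the branching points at which it follows a flagged offspring. Its *sausage* $\mathcal S$ is the union of the closed $a$-balls around its marks. The particles with $\omega(\mathcal S)=0$ form a copy of $Z$, and we use this construction throughout. Adding obstacles can only remove particles.

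Under $\mathbb P$, equip $W$ with marks at the times of an independent Poisson process of rate $h$. The many-to-one formula reads
$$E^\omega\sum_{\mathsf u\in Z_t}F(\mathsf u)=\mathbb E\big[e^{\beta_2t}F;\ \omega(\mathcal S)=0\big],\tag{5}$$
where $F\ge0$ is a function of the marked lineage. It also holds for particles stopped at a hitting time. We write $\mathbb P^c$ when $W$ has drift $ce_1$.

The descendants of a particle that acquire no new marks form a BBM of rate $\beta_1$, which does not feel $\omega$. We call it the *basic process*. With probability tending to one as $s\to\infty$, it has at time $s$:

- **(B1)** at least $e^{\beta_1s/2}$ particles within distance $s^{2/3}$ of its starting point;
- **(B2)** for weak obstacles, a particle that has advanced by $v_0s/2$ in direction $e_1$.

For (B1), note that its size is of order $e^{\beta_1s}$, while the expected number of particles farther away is $o(e^{\beta_1s})$. For (B2), note that its speed is $\sqrt{2\beta_1}>v_0/2$.

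## 5.2. Proof of Claim 1

The kernel $T_s$ lies between $e^{\beta_1s}$ and $e^{\beta_2s}$ times the heat kernel. The parabolic Harnack inequality, used in each space variable, gives
$$T_s(x,y)\le e^{C\tau}T_{s+\tau}(x',y')\qquad(s,\tau\ge1,\ \ |x-x'|,|y-y'|\le\tau).\tag{6}$$
The quantity $\underline T_s(x,y):=\inf_{x'\in B(x,1)}\int_{B(y,1)}T_s(x',\cdot)$ is supermultiplicative. Hence $I(w):=-\lim n^{-1}\mathbf E\log\underline T_n(0,nw)$ exists and is radial and convex. The lower bound on $I$ is clear. The upper bound follows from (6) and Jensen's inequality for the Brownian bridge.

For $w\ne0$, Kingman's theorem gives the same limit without $\mathbf E$. So (2) holds on any fixed finite set of values of $(x,y,s)/t$ with $x\neq y$. It extends to all values by (6) and the continuity of $I$.

The first moment gives $M_t\le v_*t+o(t)$. For the converse, let $0<v'<v_*$, so that $I(v'e_1)<0$. By (B1), at time $\varepsilon t$ there are $e^{\beta_1\varepsilon t/2}$ particles in $B(0,t^{2/3})$. Divide the remaining time into a fixed number of steps of duration $s\le\beta_1\varepsilon t/(8\beta_2)$. By (2), a particle in $B(isv'e_1,t^{2/3})$ has after one step at least two descendants on average in $B((i+1)sv'e_1,t^{2/3})$. The second moment of this number is at most $2e^{2\beta_2s}$. By Chebyshev's inequality, with high probability the population in the successive balls does not decrease. Thus $M_t\ge(1-\varepsilon)v't-t^{2/3}$. □

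## 5.3. A renewal structure, and the proof of Claim 2

Consider a marked path stopped at $H_L$, where $L\ge0$ is an integer called its *length*. Let $N$ be its number of marks, and define its *size* as $\zeta:=H_L+N+\sup|W|$. A level $k\in\{0,\dots,L-1\}$ is a *cut* if $H_{k+1}-H_k\ge1$ and every mark after time $H_k$ has first coordinate larger than $k+1$.

A *head* is a path with no cut; it may have length zero. A *piece* is a path whose only cut is $0$. Splitting at the cuts writes every path uniquely as a head followed by pieces, and every such concatenation arises in this way. The sausages of the parts are disjoint, because $a\le1/2$.

**Lemma 3.** *Let $\mathcal C_k$ be the event that a path of length $k$ has no cut in $\{1,\dots,k-1\}$. There are $c_0,C>0$, depending only on $d$ and $\beta_2$, such that*
$$\mathbb E^{v_0}[e^{4c_0\zeta};\mathcal C_k]\le Ce^{-c_0k}.\tag{7}$$
*Moreover,*
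$$\lim_{h\to0}\sum_k\mathbb E^{v_0}\big[(e^{4\lambda N}-1)e^{2c_0\zeta};\mathcal C_k\big]=0.\tag{8}$$

**Proof.** Under $\mathbb P^{v_0}$, a given level is a cut of the infinite path with probability bounded below, uniformly in $h\le\beta_2$. A failure is detected at a stopping time, and we then try the first level not yet reached. The trials are i.i.d. The advance during a failed trial has an exponential tail, because the path backtracks by $x$ with probability $e^{-2v_0x}$. Hence $\mathbb P^{v_0}(\mathcal C_k)\le Ce^{-ck}$.

The size $\zeta$ is at most a sum of $k$ i.i.d. variables with exponential moments, so the Cauchy–Schwarz inequality gives (7) for small $c_0$. It also gives (8), since
$$\mathbb E^{v_0}(e^{4\lambda N}-1)^2\le\mathbb E^{v_0}\exp\{h(e^{8\lambda}-1)H_k\}-1\le e^{C'hk}-1$$
for small $h$. □

By the Feynman–Kac formula and (5), the expectation defining $\alpha$ equals
$$z_L(g):=\mathbb E\,e^{(\beta_2-g)H_L-\nu|\mathcal S|}.$$
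This is supermultiplicative in $L$, so $\alpha$ exists. It is concave, and $\sqrt{2(g-\beta_2)}\le\alpha(g)\le\sqrt{2(g-\beta_1)}$. For small $h$ the function $g/\alpha(g)$ therefore has a minimizer $\gamma$, and $(\gamma,\mu)\to(2\beta_2,v_0)$ as $h\to0$. Put
$$\Psi(g,m):=\sum_{k\ge1}\mathbb E\big[e^{(\beta_2-g)H_k+mk-\nu|\mathcal S|};\ \text{the path of length $k$ is a piece}\big].$$
For $(g,m)$ near $(2\beta_2,v_0)$, the measure $e^{(\beta_2-g)H_k+mk}\,d\mathbb P$ is at most $e^{c_0\zeta}d\mathbb P^{v_0}$. By (7), $\Psi$ is smooth there, and the analogous sum over heads is finite. The series $\sum_Le^{mL}z_L(g)$ equals that sum times $\sum_n\Psi(g,m)^n$. Comparing abscissas of convergence gives $\Psi(g,\alpha(g))=1$.

The terms of $\Psi(\gamma,\mu)$ thus define a probability law $q$ on pieces. Let $\ell$ and $\tau$ be the length and the duration of a piece. Implicit differentiation gives
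$$\alpha'(\gamma)=q[\tau]/q[\ell],\qquad\alpha''(\gamma)=-q[(\tau-\alpha'(\gamma)\ell)^2]/q[\ell]<0.$$
So the minimizer is unique, and the relation $\gamma\alpha'(\gamma)=\mu$ becomes
$$q[\gamma\tau-\mu\ell]=0.\tag{9}$$
Finally, $\Psi(2\beta_2,v_0)$ would equal $1$ if $\nu$ were $0$, so it is smaller than $1$. Hence $\alpha(2\beta_2)>v_0$ and $v<v_0$. □

# 6. Proof of Theorem 1

The proof has three parts. We show that the leading lineages are ballistic and carry many marks. We then show that a transversal excursion of such a lineage can be traded for a larger $M_t$. Finally we destroy all leading lineages by adding very few obstacles.

Fix $\eta\in(0,v_0/10]$ and $b\ge1$. An integer $j$ is a *cone time* of a lineage $(X_s)_{s\le t}$ if
$$|X_{j+s}-X_j-v_0se_1|\le\eta|s|+b\qquad(-j\le s\le t-j).\tag{10}$$
Its *level* is $\lfloor X_j^1\rfloor$, where superscripts denote coordinates. It is *marked* if the lineage has a mark during $[j,j+1)$.

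## 6.1. Part I: Marked cone times

**Lemma 4.** *For every $\eta$ there are $b$ and $h_0$ such that, for each $h<h_0$, the following holds with some $c_1>0$. Let $\delta>0$ and $x_t\ge v_*t-o(t)$. With $\mathsf P$-probability tending to one, for every integer $s\in[\delta t,t/4]$, every particle of $Z_t$ in $\{x_1\ge x_t\}$ has at least $c_1s$ marked cone times in $[s,2s)$.*

**Proof.** By convexity there is $\mu_*>0$ with $I(w)\ge\mu_*(|w|-v_*)$. Put $\gamma_*:=\mu_*v_*$. The upper bound on $I$ at $|w|=\mu_*$ gives
$$\gamma_*\ge\bar\beta+\mu_*^2/2.\tag{11}$$
Since $2\bar\beta\le v_*^2\le v_0^2$, it follows that $(\mu_*-v_*)^2\le2h$. We may therefore assume $|\mu_*-v_0|\le\eta/2$.

With probability tending to one, no particle leaves $B(0,2v_0t)$ before time $t$, so we count only lineages that stay in this ball. Let $J\subset[0,t]$ be an interval, and let $\mathcal B$ be a property of the increments and marks of a lineage during $J$.

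Count the particles in $\{x_1\ge x_t\}$ that have property $\mathcal B$. Insert the factor $e^{\mu_*X^1_t-\gamma_*t+o(t)}\ge1$ in (5), use (2) before and after $J$, and ignore the obstacles during $J$. By (11), the quenched expectation of the count is at most
$$e^{o(t)}e^{(\beta_2+\mu_*^2/2-\gamma_*)|J|}\,\mathbb P^{\mu_*}(\mathcal B)\le e^{o(t)}e^{(1-p)h|J|}\,\mathbb P^{\mu_*}(\mathcal B).\tag{12}$$
This holds uniformly in $J$ and $\mathcal B$, on a set of environments whose probability tends to one.

Call an interval $J'$ with endpoints in $\mathbb Z\cup\{t\}$ *irregular* if the oscillation of $X_s-v_0se_1$ on it exceeds $\eta(|J'|-1)+b$. An integer that is not a cone time is an endpoint of an irregular interval. Gaussian bounds give
$$\mathbb P^{\mu_*}(J'\text{ is irregular})\le\varepsilon_be^{-c|J'|},$$
where $c=c(d,\eta)$ and $\varepsilon_b\to0$ as $b\to\infty$. If $h<c$, then (12) excludes all irregular intervals longer than any fixed multiple of $t$.

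Now take $J=[s,2s]$. Let $\mathcal N$ be the number of integers covered by irregular subintervals of $J$. Among these intervals there is a disjoint family of total length at least $\mathcal N/4$. Summing over disjoint families and using independence, we get
$$\mathbb E^{\mu_*}e^{c\mathcal N/8}\le(1+C\varepsilon_b)^s.$$
For large $b$, therefore, $\mathbb P^{\mu_*}(\mathcal N>ps/8)\le e^{-c's}$, where $c'>0$ does not depend on $h$.

Given the path, each uncovered $j$ has a mark in $[j,j+1)$ with probability $1-e^{-h}$, independently of the others. Take $h<c'$ and then $c_1$ small. By the binomial large deviation bound, the $\mathbb P^{\mu_*}$-probability that fewer than $3c_1s$ uncovered integers have such a mark is at most $2e^{-(1-p/4)hs}$. This too is excluded by (12).

An uncovered integer at distance at least $c_1s/2$ from the ends of $J$ is a cone time, since there are no long irregular intervals. The lemma follows. □

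## 6.2. Part II: Cutting and rotating the medium

**Lemma 5.** *If $\eta=\eta(d,\beta_2)$ is small enough, then for every $b$ there is $k_1$ with the following property. Let $k_0,r\ge k_1$, $0\le\theta\le\eta$ and $0\le l\le r/2$, where $\theta l=0$, and $\theta=0$ if $d=1$. Let $E$ be the event that some particle of $Z_t$ in $\{x_1\ge\xi\}$ has a cone time $j\le t/2$ at level $r$ with*
$$k:=l+X_j^2\sin\theta\ge k_0 .$$
*Then, for every $t'\ge0$ in $[t-k_0/(8v_0),\,t]$,*
$$\mathsf P(E)\le2\,\mathsf P\big(M_{t'}\ge\xi+k_0/16-l-r\theta^2\big).$$

**Proof.** Constants in this proof depend only on $d$ and $\beta_2$. We take $k_1\ge(b+1)/\eta$.

*The new medium.* Let $R_\theta$ map $(x_1,x_2)$ to $(x_1\cos\theta+x_2\sin\theta,\ x_2\cos\theta-x_1\sin\theta)$ and fix the other coordinates. Define the rigid motion
$$\Phi(x):=(r+l)e_1+R_\theta(x-re_1).$$
Let $\Pi:=\{x_1<r\}$. Define $\omega'$ to be $\Phi(\omega)$ on $\Pi\cap\Phi\Pi$, to be $\omega$ on $\Pi^c$, and to be an independent Poisson process of intensity $\nu$ elsewhere. The first two parts use disjoint portions of $\omega$, so $\omega'$ has law $\mathbf P$.

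The region $O:=\{x:x_1<r-1,\ \Phi(x)_1<r-1\}$ contains the origin. Stop the particles of $Z$ when they leave $O$. The map $\Phi$ carries this stopped process to the process in $\omega'$ started at $\Phi(0)$ and stopped on leaving $\Phi O$. In $\{x_1>r+1\}$, the obstacle sets of $\omega$ and $\omega'$ coincide.

*Geometry.* Consider a lineage that realizes $E$. By (10),
$$X_{j+s}=X_j+v_0se_1+O(\eta(k+|s|)),\qquad\Phi(X_{j+s})=X_j+(k+v_0s)e_1+O(\eta(k+|s|)).$$
So the lineage leaves $O$ at a time $s_0=j-k/v_0+O(\eta k)$. Its exit point $y$ satisfies
$$y=X_j-ke_1+O(\eta k),\qquad\Phi y=X_j+O(\eta k).$$
Define the following functions of $y$ alone:
$$k':=r-y_1,\qquad\tau:=(1+C_1\eta)k'/v_0,\qquad B:=B(\Phi y,C_2\eta k').$$
Choose $C_1$ large, then $C_2$ large, then $\eta$ small. The lineage is then in $B$ at time $s_0+\tau$, and it stays in $\{x_1>r+1\}$ from that time on. Furthermore,
$$k'\ge k_0/2,\qquad s_0+\tau\le t,\qquad|\Phi y-y-k'e_1|\le C_2\eta k'.\tag{13}$$

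*Comparison for one stopped particle.* Fix $(s_0,y)$ satisfying (13). Let $f(x)$ be the quenched probability that a particle at $x$ has, after time $t-s_0-\tau$, a descendant in $\{x_1\ge\xi\}$ whose lineage stays in $\{x_1>r+1\}$. This function is the same for $\omega$ and $\omega'$.

In $\omega$, let $\pi$ be the probability that a particle at $y$ has, after time $\tau$, a descendant in $B$ that succeeds in this sense. Since $\beta_2=v_0^2/2$, we have $\beta_2\tau-|x-y|^2/(2\tau)\le C\eta k'$ for $x\in B$. The first moment gives
$$\pi\le1\wedge\Big(e^{C\eta k'}\int_Bf\Big).$$

In $\omega'$, run the basic process from $\Phi y$ for time $k'/(4v_0)$. By (B1), with probability at least $0.9$ it has $e^{\beta_1k'/(8v_0)}$ particles in $B(\Phi y,\eta k')$. Follow one unmarked line from each of them for another time $k'/(4v_0)$. Each endpoint has density at least $e^{-C\eta k'}$ on $B$. For small $\eta$, the probability that one of them succeeds is therefore at least
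$$1-\exp\Big(-e^{\beta_1k'/(8v_0)-C\eta k'}\int_Bf\Big)\ge(1-e^{-1})\pi.$$
The successful descendant is in $\{x_1\ge\xi\}$ at time $t-\tau+k'/(2v_0)$, which is at most $t'-k_0/(8v_0)$. By (B2), with probability at least $0.9$ it has a descendant in $\{x_1\ge\xi+k_0/16\}$ at time $t'$. Altogether this happens with probability at least $\pi/2$.

*Conclusion.* The stopped particles evolve independently, and by concavity
$$1-\prod_i(1-\pi_i/2)\ge\tfrac12\Big(1-\prod_i(1-\pi_i)\Big).$$
Average over the stopped process and the media. The lemma follows because the new process starts at $\Phi(0)$, and $\Phi(0)_1\le l+r\theta^2$. □

## 6.3. Part III: Adding obstacles

Fix $\eta$ by Lemma 5, and then $b$, $h$ and $c_1$ by Lemma 4. The constants $c,C$ below may depend on these, but not on $\kappa$, $\sigma$, $n$ or $t$. Suppose that along a sequence $t\to\infty$ there are $m=m_t$ and $\sigma=\sigma_t$ with
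$$\mathsf P(|M_t-m|>\sigma)\le\kappa,\qquad\sigma_0\le\sigma=o(t),\tag{14}$$
where $\sigma_0$ is a large constant. By Claim 1, $m-\sigma\ge v_*t-o(t)$. Call the particles of $Z_t$ in $\{x_1\ge m-\sigma\}$ *leading*.

By (10), at most $C$ cone times of a lineage share a level. For large $s$, cone times in $[s,2s)$ have levels in $[v_0s/2,3v_0s]$.

*There are few leading particles.* Apply Lemma 5 at time $t+\sigma$, with $t'=t$, $\theta=0$, $l=k_0=8v_0\sigma$ and $\xi=m+2\sigma+l$. For each level $r$ of order $t$, the corresponding event has probability at most $2\kappa$. By Lemma 4, if $M_{t+\sigma}\ge\xi$, then with high probability at least $ct$ of these $Ct$ events occur. Hence
$$\mathsf P(M_{t+\sigma}\ge\xi)\le C\kappa+o(1).$$
If $A_0$ is a large constant, then among $e^{A_0\sigma}$ independent Brownian motions one advances by $(3+8v_0)\sigma$ in time $\sigma$ with probability at least $1/2$. Therefore
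$$\mathsf P(\text{there are more than }e^{A_0\sigma}\text{ leading particles})\le C\kappa+o(1).\tag{15}$$

*Leading particles stay near the axis.* Fix $n$, and consider the scales $s_i:=\lfloor2^{-i-1}t\rfloor$, $1\le i\le n$. Call a level $r$ *bad* if some leading particle has a cone time $j\le t/2$ at level $r$ with $|X_j^\perp|_\infty\ge128\sqrt{\sigma r}$. For $d=1$ no level is bad. For $d=2,3$, apply Lemma 5 with $t'=t$, $l=0$, $\theta=\sqrt{\sigma/r}$, $k_0=64\sigma$ and $\xi=m-\sigma$. By symmetry, each level of order $t$ is bad with probability at most $8\kappa$.

Call the scale $s_i$ bad if $[v_0s_i/2,3v_0s_i]$ contains more than $c_2s_i$ bad levels, where $c_2$ is a small constant. By Markov's inequality, used twice, more than $n/2$ scales are bad with probability at most $C\kappa$. Put
$$\Lambda_i:=\{x:v_0s_i/4\le x_1\le4v_0s_i,\ |x^\perp|\le C\sqrt{\sigma s_i}\}.$$
Suppose that the event of Lemma 4 occurs and that $s_i$ is not bad. Then every leading particle has $c_1s_i/2$ marked cone times in $[s_i,2s_i)$ whose levels are not bad. By (10), the balls around the corresponding marks lie in $\Lambda_i$, and a fixed fraction of them are disjoint. So every leading particle satisfies
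$$|\mathcal S\cap\Lambda_i|\ge cs_i.\tag{16}$$

*The perturbation.* Add to $\omega$ an independent Poisson process $\tilde\omega$ with intensity
$$\epsilon(x):=\sum_{i=1}^n\frac{A\sigma}{ns_i}1_{\Lambda_i}(x).$$
If (16) holds for $n/2$ scales, a given leading particle survives the addition with probability at most $e^{-cA\sigma/2}$. Fix $A$ so large that $e^{A_0\sigma-cA\sigma/2}\le1/4$ for all $\sigma\ge1$. By (15), in the medium $\omega+\tilde\omega$ the event $\{M_t\ge m-\sigma\}$ has probability at most $1/4+C\kappa+o(1)$. In the medium $\omega$ it has probability at least $1-\kappa$.

Now fix $\kappa$ small. For large $t$, the laws of $\omega$ and $\omega+\tilde\omega$ are then at total variation distance at least $1/2$. The density of the second law with respect to the first has second moment $\exp(\nu^{-1}\int\epsilon^2)$. Since the $\Lambda_i$ have bounded overlap,
$$c\le\int\epsilon^2\le\frac{C\sigma^{(d+3)/2}}{n^2}\sum_{i=1}^ns_i^{(d-3)/2}.$$
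Taking $n=1$ gives $\sigma\ge ct^{1/2}$ for $d=1$, and $\sigma\ge ct^{1/5}$ for $d=2$. For $d=3$ we get $\liminf\sigma^3\ge cn$ for every $n$, so $\sigma\to\infty$. These conclusions hold along every sequence satisfying (14), which proves the theorem. □

# 7. Proof of Theorem 2

## 7.1. Preparation for the proof

Let $\mathcal L_k$ be the particles of $Z$ stopped on first reaching $\{x_1=k\}$. Let $\mathcal F_k$ be generated by $\omega$ and this stopped process. If $\mathsf u\in\mathcal L_k$ arrives at time $t_{\mathsf u}$ at the point $X_{\mathsf u}$, put $V(\mathsf u):=\gamma t_{\mathsf u}-\mu k$. Its ancestor in $\mathcal L_i$ is $\mathsf u_i$.

For a single path put $V_k:=\gamma H_k-\mu k$. By (5),
$$Q_L^\omega[F]:=\mathbb E\big[e^{\beta_2H_L-V_L}F;\ \omega(\mathcal S)=0\big]=E^\omega\sum_{\mathsf u\in\mathcal L_L}e^{-V(\mathsf u)}F(\mathsf u).$$
Set $Q_L:=\mathbf EQ_L^\omega$, and let $\omega^+$ be the restriction of $\omega$ to $\{x_1>1/2\}$.

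Let $q_0$ be the measure on heads given by $e^{\beta_2H_k-V_k}d\mathbb P$, summed over their lengths $k$. By (7), the size has exponential moments under $q_0$ and $q$. Take a head $\xi_0$ according to $q_0$ and, independently, i.i.d. pieces $\xi_1,\xi_2,\dots$ with law $q$. Denote their sizes by $\zeta_i$ and their numbers of marks by $N_i$.

Let $\overline Q_L$ be the measure obtained by restricting to the event that some $\xi_0\cdots\xi_n$ has length $L$, and taking that concatenation. By Section 5.3,
$$dQ_L=e^{-\nu|\mathcal S(\xi_0)|}\,d\overline Q_L,\qquad\mathbf EQ_L^{\omega^+}\le\overline Q_L .$$
If, after time $H_k$, we ignore the points of $\omega$ in $\{x_1\le k+1/2\}$, we obtain
$$Q_L\le Q_k\otimes\overline Q_{L-k}.\tag{17}$$

Let $k_n$ and $S_n$ be the total length and the total increment of $V$ over $\xi_1,\dots,\xi_n$. By (9), $S$ is a centered random walk. Its steps have a density and exponential moments. We use the following known facts about $\pm S$, for $x,x'\ge0$.

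- **(R1)** [2, Section 2] One has $P(\min_{i\le n}S_i\ge-x)\le C(1+x)n^{-1/2}$. With the extra condition $S_n\le x'-x$, the bound becomes $C(1+x)(1+x')^2n^{-3/2}$.
- **(R2)** [10] The measures $\sqrt n\,P(\min_{i\le n}S_i\ge-x,\ S_n/\sqrt{n\operatorname{Var}S_1}\in\cdot)$ converge weakly to $\mathcal R(x)$ times the Rayleigh law, where $\mathcal R(x)\asymp1+x$.

We also need an anticoncentration bound. If $J$ is a set of indices and the event $\mathcal A$ depends only on the pieces outside $J$, then
$$\sum_{n\ge\max J}P(\mathcal A,\ k_n=L,\ |S_n-x|\le w)\le C(1+w)|J|^{-1/2}P(\mathcal A).\tag{18}$$
To see this, condition on all lengths, which determines $n$, and on all pieces except those of length one in $J$. The latter are i.i.d. and their number is binomial. The Kolmogorov–Rogozin inequality now gives (18).

Define the barrier event
$$B_L(w,m):=\{V_k\ge-w\text{ for }k\le L/4,\quad V_k\ge V_L-w\text{ for }k\ge3L/4,\quad|V_L-m|\le w\},$$
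and put $\pi_L(w):=(1+w)^3(1+L)^{-3/2}$.

**Lemma 6.** *Let $J$ be a finite set of indices containing $0$, and put $\Sigma:=\sum_{i\in J}\zeta_i$. Given $(\xi_i)_{i\in J}$, the probability that some $\xi_0\cdots\xi_n$ with $n\ge\max J$ has length $L$ and lies in $B_L(w,m)$ is at most $C\pi_L(w+\Sigma)$. In particular,*
$$\overline Q_L[B_L(w,m)]\le C\pi_L(w).$$

**Proof.** We may assume that $L$ is large and $\Sigma\le L/8$. Delete the parts indexed by $J$. What remains is a sequence of i.i.d. pieces with total length $L'\ge7L/8$. Its walk obeys the three constraints with $w':=w+C\Sigma$ in place of $w$, the barriers being imposed over length $L/8$ at each end.

Let $j:=\lfloor L/(16q[\ell])\rfloor$. Outside an event of probability $e^{-cL}$, any $j$ consecutive pieces among the first $L$ have total length at most $L/8$. There are then at least $3j$ pieces, and the barriers apply to the first $j$ and the last $j$.

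By exchangeability, move the last $j$ pieces to positions $j+1,\dots,2j$. Apply (R1) to the first two blocks of $j$ pieces and (18) to the third. This gives $C(1+w')^3j^{-3/2}$. □

## 7.2. Part I: Two lineages in the same medium

Let $\mathcal G_A$ be generated by the restriction of $\omega$ to $B(0,A)$. The next lemma is the only place where $d\ge4$ is used.

**Lemma 7.** *For weak obstacles the following hold, with norms taken in $L^2(\mathbf P)$.*

(a) $\|Q_L^{\omega^+}[B_L(w,m)]\|_2\le C\pi_L(w)$.

(b) *Let $0\le F\le1_{B_L(w,m)}$ depend on the path and on the restriction of $\omega$ to $B(W_{H_L},\rho)$, where $\rho\ge1$. Then $Y:=Q_L^\omega[F]$ satisfies*
$$\|Y-\mathbf E[Y|\mathcal G_A]\|_2\le\delta_\rho(A)\pi_L(w),$$
*where $\delta_\rho(A)\to0$ as $A\to\infty$.*

**Proof.** Let $\mathbb Q$ be the product of two copies of $\overline Q_L$, each restricted to $B_L(w,m)$. Let $\mathcal S,\mathcal S'$ be the two sausages. Let $\mathcal M_A$ be the event that $\mathcal S\cup B(W_{H_L},\rho)$ meets the corresponding set of the second path outside $B(0,A)$.

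We have $\mathbf P(\omega(\mathcal S\cup\mathcal S')=0)=e^{-\nu|\mathcal S|-\nu|\mathcal S'|+\nu|\mathcal S\cap\mathcal S'|}$. So the square of the norm in (a) is at most $\mathbb Q[e^{\nu|\mathcal S\cap\mathcal S'|}]$. Off $\mathcal M_A$, the contributions of the two paths to $Y$ are conditionally independent given $\mathcal G_A$. So the square of the norm in (b) is at most $\mathbb Q[e^{\nu|\mathcal S\cap\mathcal S'|};\mathcal M_A]$. By the Cauchy–Schwarz inequality it suffices to prove
$$\mathbb Q\big[e^{2\nu|\mathcal S\cap\mathcal S'|}\big]\le C\pi_L(w)^2,\qquad\mathbb Q[\mathcal M_A]\le o_{A\to\infty}(1)\,\pi_L(w)^2.\tag{19}$$

*Exposed parts.* The *sites* of a part are its marks and its endpoint. Call part $i$ of one path *exposed* if one of its sites is within distance $2\rho$ of a site of some part of the other path **whose size is at most $\zeta_i$**.

Fix the second path and indices $0=i_0<i_1<\dots<i_n$. A piece has no mark during its first unit of time, and $|\mathcal S|$ is translation invariant. Under $q$, the transversal increment of a piece during this unit is therefore a standard Gaussian vector, independent of all its other data. Condition on everything in the first path except these vectors for the pieces with indices outside $\{i_1,\dots,i_n\}$. This determines whether $B_L(w,m)$ occurs.

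Pieces have length at least one, and the sites of a piece lie between its initial and final levels. So at most $C_\rho\zeta_i^2$ pairs of sites have first coordinates that allow them to expose piece $i$. Integrating the Gaussian vectors successively, we get
$$P(i_1,\dots,i_n\text{ are exposed}\mid\cdots)\le\prod_{r=1}^nC_\rho\zeta_{i_r}^2(i_r-i_{r-1})^{-(d-1)/2}.\tag{20}$$
Here $C_\rho$ depends only on $d$ and $\rho$. The bound is uniform in the second path.

*The first bound in (19).* Take $\rho=1$. When the sausages of two parts meet, the larger part is exposed. Hence $\nu|\mathcal S\cap\mathcal S'|$ is at most $\lambda$ times the number of marks in exposed parts of the two paths. By symmetry and convexity, it suffices to bound the integral of
$$\exp\Big(4\lambda\sum_{i\text{ exposed}}N_i\Big)\le e^{4\lambda N_0}\sum_{J\subset\{1,2,\dots\}}\ \prod_{i\in J}(e^{4\lambda N_i}-1)1_{\{i\text{ exposed}\}},$$
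where $i$ runs over the parts of the first path. Use (20), then Lemma 6, and then $\pi_L(w+\Sigma)\le\pi_L(w)\prod_i(1+\zeta_i)^3$. The integral over the first path is at most
$$C\pi_L(w)\,q_0\big[e^{4\lambda N}(1+\zeta)^3\big]\sum_{n\ge0}\Big(C_1\,q\big[(e^{4\lambda N}-1)(1+\zeta)^5\big]\sum_{i\ge1}i^{-(d-1)/2}\Big)^n.$$
The inner sum is finite because $d\ge4$. By (8), the whole expression is at most $C\pi_L(w)$ for small $h$. The second path has total mass at most $C\pi_L(w)$.

*The second bound in (19).* On $\mathcal M_A$, one of the paths has an exposed part $i$ with $\zeta_0+\dots+\zeta_i\ge A-\rho$. By (20) and Lemma 6, the indices $i>i_*$ contribute at most $C_\rho i_*^{-1/2}\pi_L(w)^2$. For each $i\le i_*$, Lemma 6 with $J=\{0,\dots,i\}$ gives a contribution $o_{A\to\infty}(1)\pi_L(w)^2$. Let $A\to\infty$ and then $i_*\to\infty$. □

## 7.3. Part II: Asymptotics of the first moment

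Let $y,z\ge0$, $m_L=O(\log L)$ and $n_L=L/2+O(1)$. Put
$$G_L:=\{V_k\ge-y\text{ for }k\le n_L,\quad V_k\ge m_L-z\text{ for }n_L<k\le L\}.$$

**Lemma 8.** *Let $\chi\ge0$ be a bounded function of the head and a fixed number of initial pieces. Let $f\ge0$ be a bounded function of $x\in\mathbb R$ and a fixed number of final pieces, vanishing for large $x$. Then*
$$L^{3/2}Q_L[\chi\,f(V_L-m_L,\cdot);G_L]\to\mathsf a_y(\chi)\,\mathsf b_z(f).$$
*The factors do not depend on $(m_L)$ or $(n_L)$, and $\mathsf a_y(\chi)$ is nondecreasing in $y$. For large $y$ one has $\mathsf a_y(1)>0$. For large $z$ one has $\mathsf b_z(f)>0$, provided $f\ge c>0$ when $x\in[-1,-\frac12]$.*

**Proof.** *The two ends.* Weight $\xi_0\cdots\xi_j$ by $\sqrt j\,\chi\,e^{-\nu|\mathcal S(\xi_0)|}$, and require $V\ge-y$ at all its levels. We claim that the resulting measure of the final height, scaled as in (R2), converges to a constant $\mathsf a_y(\chi)$ times the Rayleigh law.

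Suppose that after piece $i_*$ we impose the barrier only at the ends of pieces. The claim then follows from (R2) and dominated convergence. If the barrier is violated inside piece $i$, that piece starts within $C\zeta_i$ of it. By (R1), the error we made is at most
$$C(1+y)\sqrt j\sum_{i_*<i\le j}i^{-3/2}(j-i+1)^{-1/2}\le C(1+y)i_*^{-1/2}.$$
This proves the claim. When $\chi=1$ and $y$ is large, the approximating constant is at least $cy$, with $c$ independent of $i_*$. Hence $\mathsf a_y(1)>0$ for large $y$.

The same argument applies to the last $j$ pieces read backwards, with weight $f(x,\cdot)$ and barrier $V_k-V_L\ge-z-x$. Call the resulting constant $\mathsf a^*_{z+x}(f(x,\cdot))$.

*The middle.* Let $\varsigma^2:=\operatorname{Var}S_1/q[\ell]$, and let $\varphi$ be the $N(0,\varsigma^2)$ density. Up to exponentially small mass, the measure $\sum_iP(k_i=n,\ S_i\in\cdot)$ has a density $p_n$ with
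$$\sup_x\big|\sqrt n\,p_n(x)-\varphi(x/\sqrt n)/q[\ell]\big|\to0.\tag{21}$$
Indeed, its Fourier transform at $\theta$ is the coefficient of $w^n$ in $(1-E[w^{k_1}e^{i\theta S_1}])^{-1}$. For small $\theta$, this function has just one pole in a fixed disc of radius larger than one, namely a simple pole at $1+\varsigma^2\theta^2/2+O(\theta^3)$. This gives (21) in the weak sense.

Except with exponentially small probability, at least $cn$ of the pieces have length one. Given the lengths, their increments are i.i.d. with a bounded density. By Gnedenko's local limit theorem, $p_n$ is asymptotically equicontinuous on the scale $\sqrt n$. This upgrades weak convergence to (21).

*Gluing.* Fix a small $\varepsilon>0$, and take $j:=\lfloor(\frac12-\varepsilon)L/q[\ell]\rfloor$ pieces at each end. Up to mass $o(L^{-3/2})$, each end has length $(\frac12-\varepsilon)L+O(L^{2/3})$. The middle then has length $n\sim2\varepsilon L$.

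If we ignore the barrier in the middle, the two previous steps give the limit
$$c_\varepsilon\,\mathsf a_y(\chi)\int_{-z}^\infty\mathsf a^*_{z+x}(f(x,\cdot))\,dx,\qquad c_\varepsilon:=\frac{E\,\varphi\big((\rho_1-\rho_2)/\sqrt{2\varepsilon}\big)}{(\frac12-\varepsilon)\sqrt{2\varepsilon}}.$$
Here $\rho_1,\rho_2$ are independent Rayleigh variables with scale $\varsigma\sqrt{1/2-\varepsilon}$. The constant $c_\varepsilon$ has a finite positive limit as $\varepsilon\to0$.

It remains to bound the effect of the barrier in the middle. Consider the probability that the middle has length $n$, ends in a given bounded interval, and oscillates by more than $x$. It is at most $Cn^{-1/2}(1\wedge nx^{-2})+e^{-cn}$. Indeed, an oscillation of $x/2$ occurs either in the first $\lfloor n/(4q[\ell])\rfloor$ pieces or in the later ones. Bound its probability by Kolmogorov's inequality and the second moment of $\zeta$, and apply (18) to a block of pieces not involved.

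After multiplication by $L^{3/2}$, the error is thus asymptotically at most
$$C\varepsilon^{-1/2}E\big[1\wedge\varepsilon(\rho_1\vee\rho_2)^{-2}\big]\le C\varepsilon^{1/2}.$$
Let $\varepsilon\to0$. □

**Corollary 9.** *There is a measurable $\Gamma(y,\omega)\ge0$, nondecreasing in $y$ and with $\mathbf E\Gamma(y,\cdot)=\mathsf a_y(1)$, that has the following property. Let $f(x,\omega)\ge0$ be bounded and vanish for large $x$. Suppose it is a uniform limit of functions that depend on $\omega$ only in a bounded set. Then, for a constant $\mathsf c_z(f)$,*
$$L^{3/2}Q_L^\omega\big[f(V_L-m_L,\omega^{W(H_L)});G_L\big]\to\Gamma(y,\omega)\,\mathsf c_z(f)\quad\text{in }L^2(\mathbf P).$$

**Proof.** By Lemma 7(a) we may assume that $f$ is local. For large $L$, the conditional expectation of the left side given $\mathcal G_A$ has the form treated in Lemma 8. The initial weight is
$$\chi_A^\omega:=1_{\{\omega(\mathcal S\cap B(0,A))=0\}}\,e^{\nu|\mathcal S\cap B(0,A)|}.$$
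The final weight $\hat f$ is the mean of $f$ for a Poisson process on the complement of $\mathcal S$. So the conditional expectation converges boundedly to $\mathsf a_y(\chi_A^\omega)\mathsf b_z(\hat f)$.

Choosing one $f$ with $\mathsf b_z(\hat f)>0$ shows that $\mathsf a_y(\chi^\omega_A)$ is an $L^2$-bounded martingale in $A$. Let $\Gamma(y,\omega)$ be its lower limit along integers $A$. Lemma 7(b) completes the proof, with $\mathsf c_z(f)=\mathsf b_z(\hat f)$. □

## 7.4. Part III: Good particles

From now on $m:=\frac32\log L+s_L$, where $s_L\to s\in\mathbb R$. Put $b_k:=-y$ for $k\le L/2$, and $b_k:=m-z$ for $k>L/2$. A particle $\mathsf u\in\mathcal L_L$ is *good* if $V(\mathsf u)\le m$ and $V(\mathsf u_k)\ge b_k$ for all $k\le L$.

**Lemma 10.** *The $\mathsf P$-probability that $V<-y$ somewhere on $\bigcup_k\mathcal L_k$ is at most $C(1+y)^3e^{-y}$. The probability that this does not happen, and that some $\mathsf u\in\mathcal L_L$ satisfies*
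$$V(\mathsf u)\le m,\qquad\min_{L/2<k\le L}V(\mathsf u_k)\le m-z,$$
*is at most $C_ye^{s-z/4}+o(1)$.*

**Proof.** We have $V_k\ge V_{k-1}-\mu$. So a lineage that first goes below $-y$ at level $k$ lies in $B_k(y+\mu,0)$. By Lemma 6, the expected number of these is at most $Ce^{-y}\pi_k(y)$. Summing over $k$ proves the first bound.

For the second bound, let $k$ be the level at which the minimum is attained. Let $j\ge\lfloor z\rfloor$ be the integer with $V_k\in(m-j-1,m-j]$. Split the path at level $k$ using (17).

If $k\le7L/8$, the two parts lie in $B_k(C\log L,0)$ and $B_{L-k}(C\log L,0)$. The expected number of such particles is at most $Ce^m(\log L)^6L^{-2}=o(1)$.

If $k>7L/8$, the parts lie in $B_k(y+1,m-j)$ and $B_{L-k}(j+1,0)$. For each $(j,k)$ we may count either the ancestors in $\mathcal L_k$ or the particles in $\mathcal L_L$. The probability is therefore at most
$$C_ye^s\sum_{j\ge\lfloor z\rfloor}\sum_{n\ge1}\min\{e^{-j},(j+2)^3n^{-3/2}\}\le C_ye^{s-z/4}.\qquad\square$$

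For $\mathsf u'\in\mathcal L_{k+1}$, let $\phi(\mathsf u')$ be the expected number of its good descendants given $\mathcal F_{k+1}$. Put
$$\Sigma_k:=\mathsf E\sum_{\mathsf u\in\mathcal L_k}\Big(\sum_{\mathsf u'\in\mathcal L_{k+1}:\ \mathsf u'_k=\mathsf u}\phi(\mathsf u')\Big)^2.$$
This dominates the expected number of ordered pairs of good particles that have the same ancestor in $\mathcal L_k$ but not in $\mathcal L_{k+1}$.

**Lemma 11.** *For $0\le k<L$ one has $\Sigma_k\le C_{y,z,s}\,(1+k\wedge(L-k))^{-5/4}$.*

**Proof.** First suppose $k\notin[L/8,7L/8]$. The continuation from $\mathsf u'$ of a good lineage lies in $B_{L-k-1}(w,m-V(\mathsf u'))$, where $w=C(1+|V(\mathsf u')-b_k|)$.

Bound $\phi(\mathsf u')$ from above by removing the points of $\omega$ in $\{x_1\le k+3/2\}$. The remaining points are independent of the process stopped at $\mathcal L_{k+1}$. By Lemma 7(a), the $L^2$ norm of this bound with respect to them is at most $Ce^{m-V(\mathsf u')}\pi_{L-k-1}(w)$.

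To sum over $\mathsf u'$, note that for $\beta_2<g<\gamma$,
$$\sum_{\mathsf u'\in\mathcal L_1}e^{-V(\mathsf u')}(1+|V(\mathsf u')|)^3\le C\int_0^\infty e^{-gt}|Z_t|\,dt.$$
The right side is bounded in $L^2(P^\omega)$ uniformly in $\omega$, by comparison with a Yule process. Minkowski's inequality gives
$$\Sigma_k\le Ce^{2m}(L-k)^{-3}\,Q_k\big[e^{-V_k}(1+V_k-b_k)^6;\ V_i\ge b_i\text{ for }i\le k\big].$$
Split according to $\lfloor V_k-b_k\rfloor$ and use Lemma 6. The last factor is at most $Ce^{-b_k}(1+k)^{-3/2}$. Hence $\Sigma_k\le C(1+k)^{-3/2}$ for $k\le L/2$, and $\Sigma_k\le C(L-k)^{-3}$ for $k>L/2$.

For $k\in[L/8,7L/8]$, the same argument applies after adding $C\log L$ to the widths $w$. This costs only a power of $\log L$. □

## 7.5. Completing the proof

*Poisson approximation.* Fix $\theta\ge0$ and define $t$ by $\gamma t=\mu L+m$. Call $\mathsf u\in\mathcal L_L$ *successful* if $t_{\mathsf u}\le t$ and it has a descendant in $\{x_1\ge L+\theta\}$ at time $t$. Then $M_t\ge L+\theta$ if and only if some particle is successful.

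For a fixed integer $r\ge0$, let $\mathcal N$ count the particles of $\mathcal L_{L-r}$ that have a good and successful descendant in $\mathcal L_L$. The event $\{\mathcal N=0\}$ does not depend on $r$. By Lemma 10,
$$\limsup_L\mathsf P(M_t\ge L+\theta,\ \mathcal N=0)\le C(1+y)^3e^{-y}+C_ye^{s-z/4}.\tag{22}$$

Suppose that $\mathsf u\in\mathcal L_{L-r}$ has respected the barrier and that $V(\mathsf u)=m+x$. Write the conditional probability that it is counted as $e^{-x}f(x,\omega^{X_{\mathsf u}})$. The function $f$ depends only on $z$, $r$ and $\theta$, and vanishes unless $-z\le x\le\mu r$. The remaining time $(\mu r-x)/\gamma$ is bounded, so $f$ is a uniform limit of local functions.

Fix $R$ and apply Corollary 9 from each particle of $\mathcal L_R$. With $c_{z,r}:=\mathsf c_z(f)$, we obtain
$$E^\omega[\mathcal N|\mathcal F_R]\to c_{z,r}\,e^sD_R^y\quad\text{in }L^1(\mathsf P),\tag{23}$$
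where
$$D_R^y:=\sum_{\mathsf u\in\mathcal L_R}1_{\{\min_kV(\mathsf u_k)\ge-y\}}\,e^{-V(\mathsf u)}\,\Gamma\big(y+V(\mathsf u),\omega^{X_{\mathsf u}}\big).$$
To justify summing the errors over $\mathcal L_R$, enlarge it to the stopping line of the free BBM, which is independent of $\omega$. Dominated convergence then applies, by Lemma 7(a) and because $\gamma>\beta_2$.

For large $z$ we have $c_{z,0}>0$. So (23) shows that $D^y_R$ is a nonnegative martingale in $R$. Let $D^y$ be its limit, and let $D':=\lim_{y\to\infty}D^y$, an increasing limit. These variables do not depend on $\theta$ or $s$.

Given $\mathcal F_R$, the count $\mathcal N$ is a sum of independent contributions $\mathcal N_{\mathsf u}$, $\mathsf u\in\mathcal L_R$. Consequently,
$$\big|P^\omega(\mathcal N=0|\mathcal F_R)-e^{-E^\omega[\mathcal N|\mathcal F_R]}\big|\le\sum_{\mathsf u}\Big(E^\omega[\mathcal N_{\mathsf u}(\mathcal N_{\mathsf u}-1)|\mathcal F_R]+E^\omega[\mathcal N_{\mathsf u}|\mathcal F_R]^2\Big).$$
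By Lemma 11, the mean of the right side is at most $2\sum_{k=R}^{L-r-1}\Sigma_k\le C(R^{-1/4}+r^{-1/4})$.

Like $\mathcal N$, the constant $c_{z,r}$ is nonincreasing in $r$ and nondecreasing in $z$. Put $c(\theta):=\lim_z\lim_rc_{z,r}$. Let $L,R,r,z,y$ tend to infinity in this order, and use (22). With the convention $0\cdot\infty=0$, we get
$$P^\omega(M_t<L+\theta)\to E^\omega\exp\big(-c(\theta)e^sD'\big)\quad\text{in }L^1(\mathbf P).\tag{24}$$

*The limit is not trivial.* Take $r=0$ and $y,z$ large. Then $\mathsf E\mathcal N$ has a positive limit by (23), and $\mathsf E\mathcal N^2$ is bounded by Lemma 11. So $\liminf\mathsf P(\mathcal N\ge1)>0$. This gives $c(\theta)>0$ and $\mathsf P(D'>0)>0$.

By Lemma 10 with $z=0$, the mean of the limit in (24) tends to $1$ as $s\to-\infty$. Hence $c(\theta)<\infty$, and $D'<\infty$ almost surely.

*Removing the lattice.* Put $t(x):=(\mu x+\frac32\log x+s+o(1))/\gamma$. By (24), along $x\in\theta+\mathbb N$,
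$$P^\omega(M_{t(x)}<x)\to E^\omega\exp\big(-c(\theta)e^{\mu\theta}e^sD'\big).\tag{25}$$
The function $c$ is monotone. By sandwiching, (25) also holds along any sequence $x\to\infty$ that converges modulo $1$ to a continuity point $\theta>0$ of $c$.

After decreasing $h_0$, the whole proof can be repeated with the levels $\sqrt2\,\mathbb Z$ in place of $\mathbb Z$. The constants $\gamma$ and $\mu$ do not change. So for some $\theta'$, the annealed probabilities $\mathsf P(M_{t(x)}<x)$ have one common limit along all sequences that converge to $\theta'$ modulo $\sqrt2$. Every progression $\theta+\mathbb N$ contains such a sequence. Thus $c(\theta)e^{\mu\theta}$ equals a constant $\bar c$.

In particular $c$ is continuous, and (25) holds as $x\to\infty$ without restriction. Taking $x=m(t)+\xi$ gives (3), with $D:=\bar c\,v^{-3/2}D'$.

*The wave.* The functions $u_T(t,x):=P^{\omega^x}(M_{T+t}\ge m(T)-x_1)$ solve (1) for $t>-T$ and take values in $[0,1]$. They are therefore locally equicontinuous, uniformly in $\omega$. By (3), $u_T(t,x)\to U(x_1+vt,\omega^x)$ in probability for each $(t,x)$. Along a subsequence the convergence is almost surely locally uniform, and the limit is the required solution.

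As $t\to\infty$, this solution increases to a steady solution $\psi$ of (1), which is a stationary random field with $\psi(0)=P^\omega(D>0)$. Take expectations in
$$\psi(0)=\mathbb E\,\psi(W_1)+\int_0^1\mathbb E\big[(\beta\psi(1-\psi))(W_s)\big]\,ds .$$
This gives $\mathbf E[\beta\psi(1-\psi)]=0$. Since $\psi$ is continuous, it is identically $0$ or identically $1$. By ergodicity the choice is deterministic, and $\mathsf P(D>0)>0$ excludes the first. Hence $D>0$ almost surely.

Finally, $P^\omega(M_t\ge m(t)-\xi)$ and $U(\xi,\omega)$ are both monotone in $\xi$, and $U$ has limits $0$ and $1$. So their $L^1(\mathbf P)$ distance tends to zero uniformly in $\xi$. By stationarity, this is (4). □

# References

[1] E. Aïdékon. Convergence in law of the minimum of a branching random walk. *Ann. Probab.* **41** (2013).

[2] E. Aïdékon and Z. Shi. The Seneta–Heyde scaling for the branching random walk. *Ann. Probab.* **42** (2014).

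[3] M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. *Mem. Amer. Math. Soc.* **44** (1983).

[4] J. Černý and F. Dalessi. Tightness of the maximum of branching random walk in random environment and zero-crossings of solutions to discrete parabolic differential equations. arXiv:2601.09214.

[5] J. Černý and A. Drewitz. Quenched invariance principles for the maximal particle in branching random walk in random environment and the parabolic Anderson model. *Ann. Probab.* **48** (2020).

[6] J. Černý, A. Drewitz and P. Oswald. On the tightness of the maximum of branching Brownian motion in random environment. arXiv:2212.12390.

[7] S. Chatterjee. A general method for lower bounds on fluctuations of random variables. *Ann. Probab.* **47** (2019).

[8] F. Comets and S. Popov. Shape and local growth for multidimensional branching random walks in random environment. *ALEA* **3** (2007).

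[9] B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

[10] D. Denisov and V. Wachtel. Random walks in cones. *Ann. Probab.* **43** (2015).

[11] A. Drewitz and L. Schmitz. Invariance principles and log-distance of F-KPP fronts in a random medium. *Arch. Ration. Mech. Anal.* **246** (2022).

[12] J. Engländer. Quenched law of large numbers for branching Brownian motion in a random medium. *Ann. Inst. H. Poincaré Probab. Statist.* **44** (2008).

[13] M. Flury. Coincidence of Lyapunov exponents for random walks in weak random potentials. *Ann. Probab.* **36** (2008).

[14] M. Freidlin. *Functional Integration and Partial Differential Equations*. Princeton University Press, 1985.

[15] F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik. The logarithmic delay of KPP fronts in a periodic medium. *J. Eur. Math. Soc.* **18** (2016).

[16] D. Ioffe and Y. Velenik. Crossing random walks and stretched polymers at weak disorder. *Ann. Probab.* **40** (2012).

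[17] S. Lalley and T. Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. *Ann. Probab.* **15** (1987).

[18] T. Y. Lee and F. Torcaso. Wave propagation in a lattice KPP equation in random media. *Ann. Probab.* **26** (1998).

[19] C. Newman and M. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* **23** (1995).

[20] M. Öz. Branching Brownian motion in an expanding ball and application to the mild obstacle problem. arXiv:2106.00575.

[21] B. Shabani. Logarithmic Bramson correction for multi-dimensional periodic Fisher-KPP equations. arXiv:1910.08178.

[22] A.-S. Sznitman. *Brownian Motion, Obstacles and Random Media*. Springer, Berlin, 1998.

[23] J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. *J. Stat. Phys.* **60** (1990).

[24] M. Wüthrich. Scaling identity for crossing Brownian motion in a Poissonian potential. *Probab. Theory Related Fields* **112** (1998).

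[25] N. Zygouras. Lyapounov norms for random walks in low disorder and dimension greater than three. *Probab. Theory Related Fields* **143** (2009).

[26] N. Zygouras. Strong disorder in semidirected random polymers. *Ann. Inst. H. Poincaré Probab. Statist.* **49** (2013).
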